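# The full Keller–Segel model collapses in corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove finite-time blow-up for the full Keller–Segel system of four parabolic equations. The domain is any bounded planar Lipschitz domain with a convex corner. Diffusivity, sensitivity and production rate are general nonlinear functions with positive limits at infinity. For every mass above an explicit multiple $m_\theta$ of the corner angle $\theta$, we construct solutions which form a Dirac mass of size exactly $m_\theta$ in the corner, and this behavior is stable under perturbation of the initial values. If $\theta$ is the smallest angle of a curvilinear polygon, then collapse is impossible below $m_\theta$. The construction requires neither symmetry nor a Lyapunov functional.

## 1 Introduction

This paper shows that the original model of Keller and Segel [15] can concentrate a positive amount of cells in one point within finite time, and it determines the mass needed for this. In a bounded domain $\Omega\subset\mathbb R^2$, the model is

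$$
\begin{aligned}
u'-\operatorname{div}(\kappa(u,v)\nabla u)&=-\operatorname{div}(u\chi(u,v)\nabla v),\\
v'-k_v\Delta v&=-r_1vp+r_{-1}w+uf(v),\\
p'-k_p\Delta p&=-r_1vp+(r_{-1}+r_2)w+ug(v,p),\\
w'-k_w\Delta w&=r_1vp-(r_{-1}+r_2)w,
\end{aligned}\tag{1.1}
$$

with homogeneous Neumann conditions and nonnegative initial values. All constants are positive.

Horstmann, Meinlschmidt and Rehberg [13] proved that (1.1) is locally well-posed on nonsmooth domains. They pointed out that blow-up had not been studied for this system, and that simulations show concentration in the smallest interior angle. We address both points. If $\kappa,\chi,f$ have positive limits $\kappa_\infty,\chi_\infty,f_\infty$ for large arguments, then the mass which collapses into a corner of angle $\theta<\pi$ is

$$
m_\theta=4\theta\,\frac{\kappa_\infty k_v}{\chi_\infty f_\infty}.\tag{1.2}
$$

No rate of convergence to these limits is required.

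### 1.1 Biological background

In (1.1), $u$ is the density of amoebae and $v$ is the concentration of the attractant which they secrete. An enzyme $p$ degrades the attractant by way of a complex $w$. Formula (1.2) contains neither the reaction rates nor the enzyme production $g$. Thus the threshold for collapse is set by the geometry and by the response of the cells at high concentrations.

### 1.2 Context and related work

The critical mass phenomenon, predicted by Childress and Percus [6], has mostly been studied for the minimal model

$$
u'=\Delta u-\operatorname{div}(u\nabla v),\qquad \tau v'=\Delta v-v+u.\tag{1.3}
$$

Its solutions are global if the mass is below $4\pi$ on a smooth domain [20], or below four times the smallest angle on a domain with convex corners [10]. Horstmann and Wang [14] found unbounded solutions without symmetry, leaving open whether the blow-up time is finite. If the equation for $v$ is elliptic, second moments give finite-time blow-up [19].

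The finite-time results known to us for the fully parabolic planar problem rest on radial symmetry. Herrero and Velázquez [12] and Schweyer [25] constructed radial collapsing solutions. Mizoguchi and Winkler [18] used the energy method of [26]; see [3, 27] for later developments of that method. The result closest to ours is that of Fuest and Lankeit [9]. By restricting radial solutions, they showed that $4\theta$ is the critical mass of (1.3) in circular sectors of angle $\theta\le\pi/2$.

A general domain has no radial solutions. Moreover, no Lyapunov functional is known for (1.1), or for its two-equation reduction with general coefficients.

### 1.3 Outline and strategy

We place a stationary state of the limiting system, a *bubble*, in the corner and add a small excess of mass. Since the coefficients may converge arbitrarily slowly, we do not prescribe the scale of the bubble. It may shrink, stall or expand. We show that the solution stays close to *some* bubble for as long as it exists. The key is a pair of localized moment estimates: a bubble which has left too much mass behind must expand, and an expanding bubble loses almost no further mass. A moment at a larger scale then limits the existence time. Repeating the argument with increasing precision identifies the collapsed mass.

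Several tools have known sources. Modulation around the bubble and the positivity of the linearized energy are central in [24, 25]. Weighted linear estimates, and the six-dimensional heat operator in the far field, appear in the gluing constructions [2, 8]. Lemma 3.6 is a quantitative form of an argument of W. Ding, presented in [5].

Chapter 2 fixes the setting and Chapter 3 contains the preliminaries. The main results are stated in Chapter 4.1 and proved in the rest of Chapter 4. Chapter 5 collects consequences and limitations.

## 2 Notations, general assumptions and definitions

Throughout, $\Omega\subset\mathbb R^2$ is a bounded Lipschitz domain. We fix $q\in\,]2,4[$ such that $1-\Delta:W^{1,q}\to(W^{1,q'})'$ is an isomorphism, cf. [13, Ch. 3.2]. By $X$ we denote the domain of the Neumann Laplacian in $L^4(\Omega)$. It embeds into $W^{1,q}$, hence into a Hölder space.

**Definition 2.1.** A point $x_*\in\partial\Omega$ is a *convex corner of angle $\theta$* if near $x_*$ the boundary consists of two $C^{1,\alpha}$ arcs which meet at the interior angle $\theta\in\,]0,\pi[$. We call $\Omega$ a *curvilinear polygon* if $\partial\Omega$ consists of finitely many $C^{1,\alpha}$ arcs meeting at angles in $]0,2\pi[$. Smooth boundary points count as angles $\pi$.

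Let $S$ be the infinite sector with vertex $0$ and angle $\theta$, and let $S_r=S\cap\{|x|<r\}$. At a convex corner there is a conformal map $\Psi$ from some $S_{2r_*}$, $r_*\le1$, onto a relative neighborhood of $x_*$ in $\Omega$. Its derivative is continuous and nonzero up to the boundary [22, Ch. 3], and we normalize $\Psi(0)=x_*$, $|\Psi'(0)|=1$.

Near the corner we always work in this chart and identify $S_r$ with its image. There $dx,\nabla,\Delta$ refer to the chart. The area measure of $\Omega$ is $d\nu=j\,dx$ with $j=|\Psi'|^2$, and the Laplacian of $\Omega$ is $j^{-1}\Delta$.

We fix a smooth nonincreasing function $\xi$ with $\xi=1$ on $[0,\frac12]$ and $\xi=0$ on $[1,\infty[$, and put $\xi_r(x)=\xi(|x|/r)$.

### 2.1 Assumptions

The following is assumed for the rest of the paper.

**Assumption 2.2.**

i) The functions $\kappa>0,\chi,f,g$ are twice continuously differentiable. For nonnegative arguments, $f,g\ge0$ and $\kappa,1/\kappa,\partial_v\kappa,\chi,f,g$ are bounded.

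ii) As $\min(u,v)\to\infty$, the functions $\kappa,\chi,f$ tend to positive limits $\kappa_\infty,\chi_\infty,f_\infty$, and $\partial_v\kappa\to0$.

## 3 Preliminaries

### 3.1 Linear estimates

We use the De Giorgi–Nash–Moser theory in the following form, cf. [16, Ch. III]. The boundary is treated by flattening and reflection, and the time-independent weight does not affect the proofs.

**Proposition 3.1.** *Let $a$ be a weak solution of $ja'=\operatorname{div}(\kappa\nabla a+a\mathbf b+E)$ in a parabolic cylinder intersected with $\Omega$ or $S$, with no flux through the boundary of the domain. Let $j(x)$ and $\kappa(t,x)$ lie between positive constants, and let $\mathbf b,E\in L^\infty(L^q)$.*

*Then a Hölder norm of $a$ on a smaller cylinder with the same top is bounded by $C(\|a\|_{L^1}+\|E\|_{L^\infty(L^q)})$. The supremum bound and the Hölder bound hold up to an initial time if the corresponding norm of the initial value is added. If $E=0$, nontrivial nonnegative solutions become positive at once.*

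**Lemma 3.2.** *At a convex corner, the Neumann heat kernel $G$ of $\Omega$ satisfies*

$$|\nabla_xG(t,x,y)|\le C(\sqrt t+|x-y|)^{-3}\qquad(x\in S_{r_*},\ y\in\Omega,\ t\le1).$$

*In particular $\|\nabla\exp(t\Delta)\varphi\|_{L^\infty(S_{r_*})}\le Ct^{-3/4}\|\varphi\|_{L^4}$, and functions in $X$ have bounded gradient in $S_{r_*}$.*

*Proof.* We have $G+t|\partial_tG|\le Ct^{-1}\exp(-c|x-y|^2/t)$ by [21, Ch. 6]. The Neumann problem in a convex sector has local $W^{2,s}$ regularity for some $s>2$ [11, Ch. 4]. Apply this to $\Delta_xG=j\partial_tG$ on a ball of radius comparable to $\sqrt t$. The remaining assertions follow by integration. ∎

### 3.2 Maximal solutions

By [13, Thm. 4.3], initial values in $X^4$ give a unique solution on a maximal interval $[0,T[$. On compact subintervals, each component lies in $W^{1,s}(L^{q/2})\cap L^s(\operatorname{dom}_{L^{q/2}}\Delta)$ with a suitable large $s$, and is Hölder continuous with values in $W^{1,q}$.

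**Proposition 3.3.** *Let the initial values be nonnegative.*

i) *The solution is nonnegative, and $m=\int_\Omega u$ is constant.*

ii) *For $t<T$ with $t\le T_1<\infty$, the $L^4$ norms of $v$, $vp$ and $w$ are bounded in terms of $T_1$, $m$ and the $L^8$ norms of $v_0,p_0,w_0$.*

iii) *If $T<\infty$, then $u$ is unbounded.*

*Proof.* i) The first equation is linear and homogeneous in $u$ once its coefficients are regarded as given. The other reaction terms are quasipositive.

ii) The derivatives of $\int(v+w)$ and $\int(p+w)$ are at most $Cm$. So $v$ and $p$ are subsolutions of heat equations with sources bounded in $L^1$. Since $\|\exp(t\Delta)\|_{L^1\to L^8}\le C(1+t^{-7/8})$, they are bounded in $L^8$. This bounds $vp$, and then $w$, in $L^4$.

iii) Suppose that $u$ is bounded and $T<\infty$. By ii) and maximal regularity, $v,p,w$ belong to the solution class on all of $]0,T[$. By Proposition 3.1, $\kappa(u,v)$ is uniformly continuous.

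The operators $-\operatorname{div}\kappa\nabla$ on $(W^{1,q'})'$ therefore have the common domain $W^{1,q}$ [13, Ch. 3.2], and each has maximal regularity [1, Ch. 11]. Such a continuous family has nonautonomous maximal regularity [23], so $u\in L^{2s}(W^{1,q})$. The first equation now gives $u'-\kappa\Delta u\in L^s(L^{q/2})$.

At each fixed time, $\kappa\Delta$ generates a symmetric Markov semigroup for the measure $\kappa^{-1}dx$, and hence has maximal regularity on $L^{q/2}$ [17]. By [23] again, $u$ belongs to the solution class on $]0,T[$. The solution can thus be continued, a contradiction. ∎

We now replace $t,v,u$ by $\kappa_\infty t$, $\chi_\infty v/\kappa_\infty$ and $\chi_\infty f_\infty u/(\kappa_\infty k_v)$. The first two equations become

$$
u'=\operatorname{div}(\kappa\nabla u-\chi u\nabla v),\qquad \tau v'=\Delta v+fu+h.\tag{3.1}
$$

Here $\tau=\kappa_\infty/k_v$, the three limits equal $1$, and $m_\theta=4\theta$. The enzyme enters only through $h$, which is bounded in $L^4$ by Proposition 3.3. All further proofs use this normalization.

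Put $P=\int_0^u\kappa(s,v)\,ds$ and $N=\chi u+\partial_vP$, so that the flux in (3.1) is $\nabla P-N\nabla v$. For every $\delta>0$ there are $C_\delta$ and $v_\delta$ such that

$$
\Theta:=|P-u|+|N-u|+u\bigl(|\kappa-1|+|\chi-1|+|f-1|\bigr)\le\delta u+C_\delta\quad\text{if }v\ge v_\delta.\tag{3.2}
$$

### 3.3 Bubbles and two Liouville theorems

For $\lambda>0$ let

$$
U_\lambda=\frac{8\lambda^2}{(\lambda^2+|x|^2)^2},\qquad V_\lambda=-2\log(\lambda^2+|x|^2),\qquad Z_\lambda=\frac{4\lambda^2}{\lambda^2+|x|^2}.
$$

Omitting the index, we have $\int_SU\,dx=4\theta$ and

$$
\begin{gathered}
-\Delta V=U,\qquad\nabla U=U\nabla V,\qquad x\cdot\nabla V=Z-4,\qquad\nabla Z=-xU,\\
\lambda\partial_\lambda V=-Z,\qquad\lambda\partial_\lambda U=-\operatorname{div}(xU)=U(2-Z).
\end{gathered}\tag{3.3}
$$

In this subchapter $\lambda=1$ and $\theta<\pi$. The limiting system, linearized at the bubble, is

$$
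a'=\operatorname{div}(U\nabla\mu),\qquad\tau z'=\Delta z+a,\qquad\mu:=a/U-z,\tag{3.4}
$$

with Neumann conditions on $\partial S$. It has the stationary solution $(U(2-Z),-Z)$.

**Lemma 3.4.** *Let $(a,z)$ be a weak solution of (3.4) in $]-\infty,0[\,\times S$, and let $L>0$. Suppose that, for a Lipschitz function $\beta(t)$, the functions $a_0=a-\beta U(2-Z)$ and $z_0=z+\beta Z$ satisfy*

$$
|a_0|\le\frac C{(1+|x|)^{5/2}},\qquad|\nabla z_0|\le C\,\frac{\log(2+|x|)}{1+|x|},\qquad\int_Sa_0\xi_L\,dx=0
$$

*at all times. Then $a_0=0$.*

*Proof.* We first record two facts about the sector.

(a) A Neumann solution of $\Delta\varphi+U\varphi=0$ of sublinear growth is a multiple of $2-Z$. Indeed, its angular modes have the orders $n\in\frac\pi\theta\mathbb N_0$, and the radial factor which is regular at $0$ is $r^n\bigl(n+\frac{1-r^2}{1+r^2}\bigr)$. If $n\ne0$, then $n>1$ and this factor grows like $r^n$.

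(b) We have $\int|\nabla\varphi|^2\ge\int U(\varphi-\bar\varphi)^2$, where $\bar\varphi$ is the mean with weight $U$. Indeed, the metric $\frac12U|dx|^2$ makes $S$ a lune of the unit sphere, whose first positive Neumann eigenvalue is $2$.

After convolution in time, we may assume that all time derivatives of $a_0$, $\nabla z_0$ and $\beta'$ obey the same bounds as these functions.

Fix $t_0$ and $r\ge1$, and subtract $\beta(t_0)$ times the stationary solution. On the cylinder $r/2<|x|<2r$, $t_0-r^2<t\le t_0$, the resulting solution satisfies $r^2|a|+r|\nabla z|\le C\log(2r)$. Rescaling, reflection and interior estimates give, for $|x|=r$,

$$
r^4|a'|+r^5|\nabla a'|+r^2|z'|+r^3|\nabla z'|+r^3|U\nabla\mu|\le C\log(2r).
$$

The same bounds hold for further time derivatives. In particular $\int a'=0$. The quantity

$$
\mathcal E=\int_S\Bigl(\frac{a'^2}U-2a'z'+|\nabla z'|^2\Bigr)=\int_Sa'\mu'-\tau\int_Sz'z''
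$$

is therefore bounded in time. It is nonnegative by (b), and

$$\mathcal E'=-2\int_SU|\nabla\mu'|^2-2\tau\int_S|z''|^2.$$

Choose $t_n\to-\infty$ with $\mathcal E'(t_n)\to0$. Since $|\mu'|\le C\log(2+|x|)$, a subsequence of $\mu'(t_n)$ tends to a constant in $L^2_{\rm loc}$. The second expression for $\mathcal E$ shows that $\mathcal E(t_n)\to0$ along it. Hence $\mathcal E\equiv0$, and so $\nabla\mu'=0$ and $z''=0$.

By (a), applied to $a'/U$, and by the decay of $z'$, we get $a'=cU(2-Z)$ and $z'=-cZ$. Thus $\operatorname{div}(U\nabla\mu)=-c\operatorname{div}(xU)$, and the angular mean of $\mu$ equals $-c|x|^2/2$ up to a constant. At a fixed time $\mu=O(|x|^{3/2})$ at infinity, so $c=0$.

Testing $\operatorname{div}(U\nabla\mu)=0$ with $\xi_r^2\mu$ now gives $\int_{S_{r/2}}U|\nabla\mu|^2\le C/r$. Hence $\mu$ is constant in space. Since also $z'=0$, fact (a) applies to $a/U$, and $a_0$ is a multiple of $U(2-Z)$. Finally, $\int U(2-Z)\xi_L=\int Ux\cdot\nabla\xi_L<0$, so $a_0=0$. ∎

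**Lemma 3.5.** *Let $a'=\Delta a+4|x|^{-2}x\cdot\nabla a$ in $]-\infty,0[\,\times S$, with Neumann conditions on $\partial S\setminus\{0\}$. If $|a|\le|x|^{-5/2}$, then $a=0$.*

*Proof.* For radial functions this is the heat equation in $\mathbb R^6$. Let $H(t,|x|)\le Ct^{-5/4}$ be its solution with initial value $|x|^{-5/2}$. For every $\sigma>0$, the maximum principle gives

$$|a(t,x)|\le H(t-t_0,|x|)+\sigma(1+|x|^{-4})\qquad(t>t_0).$$

Let $\sigma\to0$ and $t_0\to-\infty$. ∎

### 3.4 An inequality for subcritical mass

Let $\Omega$ be a curvilinear polygon with smallest angle $\theta\le\pi$. We use two results from [4, 7]. For each $\theta'<\theta$, sets $E\subset\Omega$ of sufficiently small measure satisfy $\operatorname{Per}(E;\Omega)^2\ge2\theta'|E|$. Moreover,

$$
\log\int_\Omega\exp v\le\frac1{8\theta}\|\nabla v\|_{L^2}^2+C(1+\|v\|_{L^1}).\tag{3.5}
$$

**Lemma 3.6.** *Let $0<m<4\theta$. For strictly positive $u\in W^{1,q}$ of mass $m$ and $v\in\operatorname{dom}_{L^2}\Delta$, put*

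$$\mu=\log u-v,\qquad z=\Delta v+u,\qquad D=\int_\Omega(u|\nabla\mu|^2+z^2).$$

*Then $\int_\Omega(u^2+u|\nabla v|^2)\le C(1+D)$, where $C$ depends only on $m$ and $\Omega$.*

*Proof.* Let $a(s)=|\{u>s\}|$, $M(s)=\int_{u>s}u$ and $n(s)=\int_s^\infty a=M(s)-sa(s)$. Let further

$$G(s)=-\frac d{ds}\int_{u>s}\frac{|\nabla u|^2}u,\qquad H(s)=-\frac d{ds}\int_{u>s}u|\nabla\mu|^2.$$

Test $-\Delta v=u-z$ with truncations of $u$, and use the coarea formula and the Cauchy–Schwarz inequality. For almost every $s$ this gives

$$
G\le M+\int_{u>s}|z|+\sqrt{GH},\qquad\operatorname{Per}(\{u>s\};\Omega)^2\le-GM'.
$$

Fix $m_1\in\,]m,4\theta[$. Call $s$ *good* if $H\le\gamma M$ and $\int_{u>s}|z|\le\gamma M$, and *bad* otherwise. For small $\gamma$ and large $s_0$, the isoperimetric inequality yields $m_1a\le-2MM'$ at almost all good levels $s\ge s_0$. At a bad level,

$$\gamma sa(s)\le H(s)+2\int_{|z|>\gamma s/2}|z|,$$

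so $\int_{\rm bad}sa\,ds\le CD$. Let $b(s)$ be the integral of $a$ over the bad levels above $s$. Then

$$
n(s)\le\frac{M(s)^2}{m_1}+b(s)\quad(s\ge s_0),\qquad sb(s)+\int_0^\infty b\le CD.
$$

Since $\int_0^\infty a=m$, for any $\gamma_1>0$ there is $s_1\in[s_0,C_{\gamma_1}(1+D)]$ with $s_1a(s_1)+b(s_1)\le\gamma_1$. It follows that $(1-m/m_1)M(s_1)\le\gamma_1$. For small $\gamma_1$ we thus have $M\le m_1/4$ on $[s_1,\infty[$. Consequently

$$
\tfrac12\|u\|_{L^2}^2=\int_0^\infty n\le ms_1+\tfrac14\int_0^\infty M+CD\le C(1+D)+\tfrac14\|u\|_{L^2}^2.
$$

The identity $\int|\nabla u|^2/u=\int\nabla u\cdot\nabla\mu+\int u(u-z)$ now bounds $\int|\nabla u|^2/u$ by $C(1+D)$. Since $\nabla v=\nabla u/u-\nabla\mu$, the claim follows. ∎

## 4 Investigation of the model

### 4.1 Precise formulation of the problem and main results

The statements in this subchapter refer to the original variables.

**Definition 4.1.** A nonnegative solution *collapses* if $T<\infty$ and $v(t_n,x_n)\to\infty$ along every sequence with $u(t_n,x_n)\to\infty$.

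**Theorem 4.2.** *Let $\Omega$ be a bounded Lipschitz domain with a convex corner $x_*$ of angle $\theta$, and let $m>m_\theta$. There is an open subset of $X^4$ which consists of positive initial values, contains some with $\int_\Omega u_0=m$, and has the following property.*

*Every solution of (1.1) starting in this set has $T<\infty$. The density $u$ remains bounded outside each neighborhood of $x_*$, and $v\to\infty$ as $(t,x)\to(T,x_*)$. There are $u_T\in L^1(\Omega)$ and $\lambda(t)>0$ with $\lambda(t)^2=o(T-t)$ such that*

$$
u(t)-\frac{\kappa_\infty k_v}{\chi_\infty f_\infty}\,U_{\lambda(t)}(\cdot-x_*)\to u_T\quad\text{in }L^1(\Omega)\quad\text{as }t\to T.
$$

*In particular, the solution collapses and $u(t)\rightharpoonup m_\theta\,\delta_{x_*}+u_T$.*

**Theorem 4.3.** *Let $\Omega$ be a curvilinear polygon with smallest angle $\theta\le\pi$. No solution with nonnegative initial values in $X^4$ and $\int_\Omega u_0<m_\theta$ collapses. If $f$ is constant, and $\kappa,\chi$ attain their limits as $u\to\infty$ uniformly in $v\ge0$, then all these solutions are global.*

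On a curvilinear polygon with a convex corner, the smallest angle therefore determines the exact threshold for collapse. Under the last hypothesis, for instance for constant $\kappa,\chi,f$, this is also the exact threshold for finite-time blow-up of any kind.

### 4.2 The proof of blow-up

**Parameters.** For a large number $K$ put

$$
\ell=\log K,\qquad\varepsilon=\ell^{3/4}K^{-2},\qquad\eta=\ell^{7/8}K^{-2},\qquad A=\eta K^{1/2},\qquad\delta=K^{-4}.
$$

We shall use the ordering

$$
\delta+A^2\ell^3\ll A/K\ll K^{-2}\ll\varepsilon\ll\eta\ll\ell K^{-2}.\tag{4.1}
$$

Fix a bounded open set $\mathcal B\subset X^4$ of strictly positive *backgrounds* $(\bar u,\bar v,p_0,w_0)$. We then choose, in this order, a large constant $L$, a large $K$, a small radius $r_0$ and a very small scale $\lambda_0$. We put $T_*=K^4\lambda_0^2$.

The symbols $C$, $O$ and $o$ refer to $K\to\infty$. They are uniform in $r_0$, $\lambda_0$, the background and time, unless a dependence is indicated.

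**Initial values.** Let $\hat U_\lambda=c_KU_\lambda\xi_{K\lambda}$, where $c_K=1+O(K^{-2})$ is chosen so that $\int_S\hat U_\lambda\,dx=4\theta$. Let $\hat V_\lambda$ be the smooth radial solution of $-\Delta\hat V_\lambda=\hat U_\lambda$ which equals $-4\log|x|$ for $|x|\ge K\lambda$. With $\rho=\lambda+|x|$, radial integration gives

$$
\begin{gathered}
\rho^2|\hat U_\lambda-U_\lambda|+\|\hat U_\lambda-U_\lambda\|_{L^1}+\rho|\nabla(\hat V_\lambda-V_\lambda)|\le CK^{-2},\\
|\partial_\lambda\hat V_\lambda|\le C\lambda\rho^{-2}\mathbf 1_{S_{K\lambda}}.
\end{gathered}\tag{4.2}
$$

We define the scale $\lambda(t)$ of a solution by

$$
\int u(t)\,\xi_{L\lambda(t)}\,d\nu=\int_SU_1\xi_L\,dx,\tag{4.3}
$$

and we take

$$
u_0=\bar u+\Bigl(1+\frac\varepsilon{4\theta}\Bigr)\hat U_{\lambda_0},\qquad v_0=\bar v+\xi_{r_*}\hat V_{\lambda(0)}.\tag{4.4}
$$

Here $\lambda(0)=(1+O(\varepsilon))\lambda_0$ is the solution of (4.3) near $\lambda_0$. It depends continuously on $\bar u$, so these initial values form an open subset of $X^4$. Any given mass $m>4\theta$ occurs among them for suitable $\mathcal B$ and large $K$, with a constant $\bar u$. Since $0\le\hat V_\lambda\le-4\log|x|$ in $S_{r_*}$, Proposition 3.3 gives $\|h\|_{L^4}\le C$.

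**The trapped regime.** From now on $U,V,Z,\rho$ are taken at $\lambda=\lambda(t)$, and

$$
\tilde u=u-U,\qquad\tilde v=v-V,\qquad R=K\lambda,\qquad\omega=\max\{\eta,A(\lambda/\rho)^{1/2}\}.
$$

With $\phi_r=(1-|x|^4/r^4)_+$, define the inner excess and the outer mass by

$$
e_r=\int u\phi_r\,d\nu-4\theta,\qquad Q_r=\int u(\xi_{4r_0}-\phi_r)\,d\nu,\qquad Q(t)=Q_{R(t)}(t).
$$

For $r,r'\le r_0$ we have

$$
Q_r\le\max\{1,(r'/r)^4\}\,Q_{r'}.\tag{4.5}
$$

**Definition 4.4.** The solution is *trapped* on a time interval if $\lambda$ is a $C^1$ solution of (4.3) there and

- (T1) $\rho^2|\tilde u|\le\omega$ in $S_{r_0}$,
- (T2) $Q\le100\varepsilon$,
- (T3) $|\lambda\lambda'|\le1/K$,
- (T4) $u\le r_0^{-2}$ in $\Omega\setminus S_{r_0}$.

In the next four lemmata the solution is trapped on an interval $[0,t_*]$ with $t_*\le T_*$. Our aim is to improve these conditions.

We have $v_0\ge-4\log(8r_0)$ in $S_{8r_0}$ and $v\ge\exp(t\Delta/\tau)v_0-Ct^{3/4}$. Hence $v\ge v_\delta$ in $S_{4r_0}$ if $r_0$ and then $\lambda_0$ are small. By (3.2) and (T3), we may therefore assume

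$$
|j-1|\le\delta\ \text{ and }\ \Theta\le\delta(u+r_0^{-2})\ \text{ in }S_{4r_0},\qquad r_0(1+\|h\|_{L^4})\le\delta,\qquad\lambda\le\delta r_0.\tag{4.6}
$$

Using (T1) inside $S_R$ and (T2) outside, we also get

$$
\|\tilde u\|_{L^1(S_{2r_0})}\le CA.\tag{4.7}
$$

**Lemma 4.5.** *If $L$ is large enough, then*

$$
|\lambda\lambda'|\le CA,\qquad\rho|\nabla\tilde v|\le CA\min\{\ell,\log(2\rho/\lambda)\}\quad\text{in }S_{4r_0}.
$$

*Proof.* Let $B=\sup|\lambda\lambda'|\le1/K$. The function $z=v-\bar v-\xi_{r_*}\hat V_\lambda$ vanishes initially. It solves the Neumann heat equation in $\Omega$, with the factor $\tau$ in front of $z'$ and with the source $F_1+F_2$, where

$$
F_1=\mathbf 1_{S_{r_0}}\bigl(fu-\hat U_\lambda/j-\tau\lambda'\partial_\lambda\hat V_\lambda\bigr),\qquad\|F_2\|_{L^4}\le C(r_0).
$$

By Lemma 3.2, the contribution of $F_2$ to $|\nabla z|$ is at most $C(r_0)T_*^{1/4}\le1$. From (T1), (4.2), (4.6) and (4.7),

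$$
|F_1|\le C(A+B)\rho^{-2},\qquad\|F_1\|_{L^1}\le C(A+B)\ell.
$$

Fix $t$ and put $\Lambda(r)=\min\{\ell,\log(2r/\lambda(t))\}$. We claim that

$$
\int_{S_r}|F_1(t-s)|\le C(A+B)\Lambda(r)\quad\text{if }r\ge\max\{\lambda(t),\sqrt s\}.\tag{4.8}
$$

If $s\le K\lambda(t)^2/4$, then $\lambda(t-s)^2\ge\lambda(t)^2/2$, and the two bounds for $F_1$ give (4.8). Otherwise $\Lambda(r)\ge\ell/2$, and the $L^1$ bound suffices.

Now apply Duhamel's formula at $(t,x)$, with $\rho=\lambda(t)+|x|$ and $d=\sqrt s+|x-y|$. Where $d\le\rho/4$, we have $\lambda(t-s)+|y|\ge\rho/2$. By Lemma 3.2, this region contributes at most $C(A+B)/\rho$ to $|\nabla z|$. By (4.8), the region $d\simeq2^i\rho$, $i\ge-2$, contributes at most $C(A+B)2^{-i}(\Lambda(\rho)+|i|)/\rho$. Summing, and using (4.2) and $|\nabla\bar v|\le C$, we obtain

$$
\rho|\nabla\tilde v|\le C(A+B)\Lambda(\rho),\tag{4.9}
$$

with $C$ independent of $L$. In particular $\rho|\nabla v|\le C$. For radial $\psi\in C^2$ supported in $\overline{S_{4r_0}}$, it follows from (4.6) that

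$$
\begin{aligned}
\frac d{dt}\int u\psi\,d\nu&=\int(P\Delta\psi+N\nabla v\cdot\nabla\psi)\,dx\\
&=\int\bigl(\tilde u(\Delta\psi+\nabla v\cdot\nabla\psi)+U\nabla\tilde v\cdot\nabla\psi\bigr)dx+O(\delta\|D^2\psi\|_{L^\infty}).
\end{aligned}\tag{4.10}
$$

For $\psi=\xi_{L\lambda}$ with $\lambda$ frozen, this is bounded by $C(L\lambda)^{-2}\bigl(A+(A+B)L^{-2}\log L\bigr)$. Since $u\ge U/2$ in $S_{L\lambda}$, the $\lambda$-derivative of the left side of (4.3) is at least $cL^{-2}/\lambda$. Differentiating (4.3) therefore gives $B\le CA+CBL^{-2}\log L$. We fix $L$ so that the last term is at most $B/2$. ∎

By (4.10), the derivative of $\int u\xi_{4r_0}\,d\nu$ is bounded by $C(r_0)$. Since $T_*$ is as small as we please,

$$
e_r+Q_r=e+O(\delta),\tag{4.11}
$$

where $e=\varepsilon$. For later use, we note that Lemmata 4.6–4.8 only require $-100\varepsilon\le e\le2\varepsilon$.

The two moment estimates come next. Put $\alpha_r=(1-|x|^2/r^2)_+$ and

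$$
W_r=\frac{r^2}3\Bigl(4\theta-\int u\alpha_r^3\,d\nu\Bigr).
$$

**Lemma 4.6.** i) *If $R/2\le r\le r_0$, then $e_r'\ge-CK^{-2}r^{-2}$.*

ii) *For $4\le k\le K$ there are functions $Y_k(t)$ and $\Gamma_k(\lambda)$ with*

$$Y_k=\Gamma_k(\lambda)+O(A\lambda^2\log^3k),\qquad\Gamma_k(0)=0,\qquad|\Gamma_k'(\lambda)|\le C\lambda,$$

*such that, whenever $k\lambda/2\le r\le r_0$,*

$$
(W_r-Y_k)'=-4\int\tilde u\phi_r\,dx+O(A/k).\tag{4.12}
$$

*Proof.* i) Test the equation for $u$ with $\phi_r$. The boundary term on $|x|=r$ is nonnegative, so

$$
\begin{aligned}
e_r'&\ge-\frac4{r^4}\int_{S_r}|x|^2(4P+Nx\cdot\nabla v)\,dx\\
&=-\frac4{r^4}\int_{S_r}|x|^2u\,(Z+x\cdot\nabla\tilde v)\,dx+O(\delta r^{-2}).
\end{aligned}
$$

Here $|x|^2Z\le4\lambda^2\le16K^{-2}r^2$ and $|x\cdot\nabla\tilde v|\le CA\ell$. Moreover $\int_{S_r}|x|^2u\le C\ell K^{-2}r^2$ by (T1). This proves i).

ii) The function $\psi=-r^2\alpha_r^3/3$ satisfies

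$$\nabla\psi=2x\alpha_r^2,\qquad\Delta\psi+\nabla V\cdot\nabla\psi=-4\phi_r+2\alpha_r^2Z.$$

By (4.10), (4.7) and (3.3),

$$
W_r'=-4\int\tilde u\phi_r\,dx+2\int\alpha_r^2(\tilde uZ-\nabla\tilde v\cdot\nabla Z)\,dx+O(A^2\ell+\delta).\tag{4.13}
$$

We show that the second term is a time derivative, up to a small error. Let $\zeta=(Z-c(\lambda))\xi_{k\lambda}$, where $c(\lambda)$ is chosen so that $\int\zeta\,d\nu=0$. Then

$$|c|+\lambda|c'|\le Ck^{-2}\log k,\qquad\|\zeta\|_{L^1}+\lambda\|\partial_\lambda\zeta\|_{L^1}\le C\lambda^2\log k.$$

The expression $|\zeta-\alpha_r^2Z|+\rho|\nabla\zeta-\alpha_r^2\nabla Z|$ is at most $Ck^{-2}\log k$ in $S_{k\lambda}$, and at most $C\lambda^2/|x|^2$ outside. Also $\rho^2|\tilde u|+\rho|\nabla\tilde v|\le CA\log(2\rho/\lambda)$. Up to $O(Ak^{-2}\log^3k)$, the second term in (4.13) therefore equals

$$
2\int(\tilde u\zeta-\nabla\tilde v\cdot\nabla\zeta)\,dx=2\tau\int v'\zeta\,d\nu+O(\delta),
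$$

where we used the equation for $v$. Define

$$
\Gamma_k'(\lambda)=-\frac{2\tau}\lambda\int Z\zeta\,d\nu,\qquad Y_k=\Gamma_k(\lambda)+2\tau\int\tilde v\zeta\,d\nu.
$$

Then $|\Gamma_k'|\le C\lambda$ and

$$Y_k'=2\tau\int v'\zeta\,d\nu+2\tau\lambda'\int\tilde v\,\partial_\lambda\zeta\,d\nu.$$

Both $\zeta$ and $\partial_\lambda\zeta$ have mean zero, and the oscillation of $\tilde v$ in $S_{k\lambda}$ is at most $CA\log^2k$. This gives the estimate for $Y_k-\Gamma_k$, and it shows that the last term is $O(A^2\log^3k)$. By (4.1), all errors are $O(A/k)$. ∎

We translate (4.12) into a law for $\lambda$. Suppose that $\lambda_*/2\le\lambda\le2\lambda_*$ on $[t_1,t_2]$. Let $r=k\lambda_*$, where $k\le K$ exceeds a fixed large constant. By (4.11), $\int\tilde u\xi_{4r_0}\,dx=O(\varepsilon)$. Subtracting this integral and using (T1) and (T2), we find

$$
\Bigl|\int\tilde u\phi_r\,dx\Bigr|+\Bigl|\int\tilde u\alpha_r^3\,dx\Bigr|\le C\varepsilon+C\int_{S_R}|\tilde u|\min\{1,|x|^2/r^2\}\,dx\le CAk^{-1/2}.
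$$

Thus $W_r=\frac{r^2}3\int_SU(1-\alpha_r^3)\,dx+O(Ak^{-1/2}r^2)$. By (3.3), the derivative of the main term with respect to $\lambda^2$ is

$$\lambda^{-2}\int U|x|^2\alpha_r^2\,dx=8\theta\log k+O(1).$$

Integration of (4.12) now yields

$$
\begin{aligned}
&(8\theta\log k+O(1))\bigl(\lambda(t_2)^2-\lambda(t_1)^2\bigr)\\
&\qquad=-4\int_{t_1}^{t_2}\!\!\int\tilde u\phi_r\,dx\,dt+O\bigl(Ak^{-1}(t_2-t_1)+Ak^{-1/2}r^2\bigr),
\end{aligned}\tag{4.14}
$$

and in particular

$$
|\lambda(t_2)^2-\lambda(t_1)^2|\le\frac{CAk^{-1/2}}{\log k}\,(r^2+t_2-t_1).\tag{4.15}
$$

For $k=K$, this shows that doubling or halving $R$ takes a time of at least $c\ell^{1/8}R^2$. Dividing an arbitrary interval at the successive doubling or halving times, we obtain

$$
|R(t)^2-R(s)^2|\le C\ell^{-1/8}\bigl(R(t)^2+|t-s|\bigr)\quad\text{for all }s,t.\tag{4.16}
$$

We also note that

$$
\int\tilde u\phi_r\,dx=e_r+O(K^{-2})\quad\text{if }R/2\le r\le r_0.\tag{4.17}
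$$

The next lemma prevents the bubble from losing mass over repeated contractions and expansions.

**Lemma 4.7.** *If $Q\ge50\varepsilon$ on $[t_1,t_2]$, then $R(t_1)\le2R(t_2)$ and $Q(t_2)\le Q(t_1)+o(\varepsilon)$.*

*Proof.* For $r\in[R/2,2R]$, (4.5) gives $Q_r\ge50\varepsilon/16$. Hence $\int\tilde u\phi_r\,dx\le-\varepsilon$ by (4.11) and (4.17).

Let $[s,t]\subset[t_1,t_2]$ be an interval on which $R$ stays in $[R(s)/2,2R(s)]$. Formula (4.14) with $k=K$ gives

$$
R(t)^2\ge(1-C\ell^{-1/8})R(s)^2+c\ell^{-1/4}(t-s).
$$

So $R$ can leave that range only by doubling, and it cannot remain there for longer than $C\ell^{1/4}R(s)^2$. Summing over successive doublings,

$$
\max_{[t_1,t_2]}R\le(1+o(1))R(t_2),\qquad t_2-t_1\le C\ell^{1/4}R(t_2)^2.
$$

Apply Lemma 4.6 i) on all of $[t_1,t_2]$ with the fixed radius $r=R(t_2)$. By (4.11) and (4.5),

$$
Q(t_2)\le Q_r(t_1)+C\ell^{1/4}K^{-2}\le(1+o(1))Q(t_1)+o(\varepsilon).
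$$

Since $Q(t_1)\le100\varepsilon$, the lemma follows. ∎

**Lemma 4.8.** *For large $K$ we have $\rho^2|\tilde u|\le\omega/2$ in $S_{r_0}$.*

*Proof.* Suppose that this fails at points $(t_K,x_K)$ for a sequence of solutions with $K\to\infty$. Let $\lambda_*$, $r$, $\omega_*$ be the values of $\lambda,\rho,\omega$ at these points. Put $k=r/\lambda_*$, $U_*=U_{\lambda_*}$ and $V_*=V_{\lambda_*}$. We have

$$j(u-U_*)'=\operatorname{div}\bigl(\kappa\nabla(u-U_*)+E\bigr),$$

where

$$
E=(\kappa-1)U_*\nabla V_*-(u-U_*)\nabla v-U_*\nabla(v-V_*)-(\chi-1)u\nabla v.\tag{4.18}
$$

Note that $|\kappa-1|U_*\le\Theta+C|u-U_*|$. After passing to a subsequence, one of three cases occurs.

*Case 1: $k$ is bounded.* In the variables given by $t=t_K+\lambda_*^2s$ and $x=\lambda_*y$, put

$$
a_K=\frac{\lambda_*^2(u-U_*)}A,\qquad z_K=\frac{v-V_*}A-\text{const},\qquad\beta_K=\frac{\log(\lambda/\lambda_*)}A,
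$$

with $z_K(0,0)=0$. By Lemma 4.5, the $\beta_K$ are uniformly Lipschitz. By (T1) and the same lemma, $a_K$ and $\nabla z_K$ are locally bounded. Proposition 3.1 and the equation for $v$ give local uniform convergence along a subsequence, and the energy inequality bounds $\nabla a_K$ in $L^2_{\rm loc}$.

By (4.6), the rescaled coefficients $j,\kappa,\chi,f$ equal $1+o(A)$ locally, and the contribution of $h$ vanishes in the limit. So the limit $(a,z)$ solves (3.4). It satisfies the bounds of Lemma 3.4, with $a_0=\lim\lambda_*^2\tilde u/A$. The orthogonality condition follows from (4.3).

If $t_K/\lambda_*^2$ stays bounded, we first extend all functions constantly to $t<0$. By (4.4) and $\varepsilon=o(A)$, the limit then starts from a multiple of the stationary solution, up to a constant in $z$. So the extension also solves (3.4).

In either situation, Lemma 3.4 gives $a_0=0$. This contradicts the choice of $(t_K,x_K)$.

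*Case 2: $k\to\infty$ and $k/K\to0$.* Here $\omega_*=Ak^{-1/2}$. In the variables given by $t=t_K+r^2s$ and $x=ry$, put $a_K=r^2(u-U_*)/\omega_*$.

For bounded $s$, (4.16) gives $\lambda/\lambda_*\to1$, and then (4.15) gives $|\lambda^2-\lambda_*^2|=o(\omega_*r^2)$. Hence, locally uniformly for $y\ne0$,

$$
r^2|U-U_*|=o(\omega_*),\qquad r\nabla v\to-\frac{4y}{|y|^2},\qquad r^3U_*|\nabla(v-V_*)|\le\frac{CA\log k}{k^2}=o(\omega_*).
$$

Thus $|a_K|\le|y|^{-5/2}+o(1)$, and $r^3E/\omega_*$ is locally bounded. By Proposition 3.1, a subsequence converges locally uniformly to a function $a$ which does not vanish identically at $s=0$.

To identify its equation, write the flux as $\nabla P-N\nabla v$ and integrate by parts as in (4.10). We use smooth test functions which vanish near $0$ and satisfy the Neumann condition. Since $\delta=o(\omega_*)$, the limit solves the equation of Lemma 3.5.

If $t_K/r^2$ stays bounded, the initial values of $a_K$ tend to zero by (4.4), and we extend $a$ by zero. Lemma 3.5 gives $a=0$, a contradiction.

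*Case 3: $k\ge cK$.* Consider the cylinder $|x-x_K|<r/4$, $\max\{0,t_K-r^2\}\le t\le t_K$. There $R\le Cr$ by (4.16), so by (T2) each time slice carries a mass of at most $C\varepsilon$. If the cylinder reaches $t=0$, then $r^2u_0\le C\varepsilon$ on its bottom.

Since $r|\nabla v|\le C$, Proposition 3.1 gives $r^2u(t_K,x_K)\le C\varepsilon$. Also $r^2U\le CK^{-2}$ at this point. Both bounds are $o(\eta)$, which is again a contradiction. ∎

**Proposition 4.9.** *The solution is trapped on $[0,T[$, with $Q\le60\varepsilon$. Moreover $T\le T_*$, and $\lambda(t)\to0$ as $t\to T$.*

*Proof.* At $t=0$ we have $\rho^2|\tilde u|\le C\varepsilon$ in $S_{r_0}$ and $Q=O(K^{-2})$. The calculation in Lemma 4.5 gives $|\lambda\lambda'|\le CA$. So (T1)–(T4) hold strictly at first.

While the solution is trapped, Lemma 4.8 improves (T1), Lemma 4.7 gives $Q\le60\varepsilon$, and Lemma 4.5 improves (T3).

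For (T4), observe that $(1-\xi_{r_0})v$ solves a heat equation whose source is bounded in $L^4$, and whose initial value is bounded in $X$, by $C(r_0)$. With Lemma 4.5, this bounds $\nabla v$ in $L^q(\Omega\setminus S_{r_0/2})$ by $C(r_0)$. Proposition 3.1 gives $|u-\bar u|\le C(r_0)T_*^\gamma\le1$ outside $S_{r_0}$, for some $\gamma>0$. This improves (T4).

By (T1), $u(t,0)\simeq\lambda^{-2}$, so $\lambda$ stays away from zero while $u$ is bounded. The implicit function theorem and continuity now show that the solution is trapped for all $t<T$ with $t\le T_*$.

Suppose that $T>T_*$, and let $r=K^2\lambda_0$, so that $T_*=r^2$. By (4.16), $R\le r$ on $[0,r^2]$. From (4.4),

$$
e_r(0)=\varepsilon+o(\varepsilon),\qquad W_r(0)=-\tfrac13\varepsilon r^2+o(\varepsilon r^2).
$$

Lemma 4.6 i) gives $e_r\ge\varepsilon-o(\varepsilon)$ on $[0,r^2]$. Moreover $|Y_K|\le C\lambda^2=o(\varepsilon r^2)$. By (4.12) and (4.17),

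$$
W_r(r^2)\le-\bigl(\tfrac13+4-o(1)\bigr)\varepsilon r^2.
$$

But $u\ge0$ and (4.11) imply $W_r\ge-(\frac13+o(1))\varepsilon r^2$. Hence $T\le T_*$.

By (T3), $\lambda$ has a limit at $T$. If this limit were positive, $u$ would be bounded, contrary to Proposition 3.3. ∎

### 4.3 The collapsed mass

*Proof of Theorem 4.2.* Consider a solution from Proposition 4.9. It is bounded away from the corner. By Proposition 3.1, $u(t)$ converges there locally uniformly to a function $u_T\in L^1$. Hence $u(t)\rightharpoonup m_0\delta_{x_*}+u_T$ for some $m_0$.

Radial integration of the estimate in Lemma 4.5 gives $v\ge3\log(r_0/\rho)-C$ in $S_{r_0}$. So $v\to\infty$ at $(T,x_*)$.

From now on let $e=m_0-4\theta$. It remains to show that $e=0$ and to establish the profile.

*Step 1. The mass $m_0$ arrives before the parabolic scale.* Choose a nondecreasing $C^2$ function $\gamma$ which equals $(s-\frac12)_+^3$ for $s\le\frac34$ and equals $1$ for $s\ge1$. For fixed $\sigma\in\,]0,1]$ and $r\ll r'\le r_0$, put

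$$y(t)=\int u\,\gamma\Bigl(\frac{|x|}{\sigma r}\Bigr)\xi_{r'}\,d\nu.$$

We have $P\simeq u$, $|N|\le Cu$ and $|x||\nabla v|\le C$. Near $s=\frac12$, the term containing $\gamma''$ dominates the terms containing $\gamma'$. Further to the right, $\gamma$ is bounded below. So the first line of (4.10) gives $y'\ge-C(\sigma r)^{-2}y-C(r')$, and

$$
y(t)\le C_\sigma\Bigl(\int u_T\xi_{r'}\,d\nu+C(r')r^2\Bigr)\qquad(T-r^2\le t<T).
$$

Let $r\to0$ and then $r'\to0$. We find that $\int_{S_{\sigma r}}u(t)\,d\nu\to m_0$ uniformly on these intervals. Since $\sigma$ is arbitrary,

$$
e_r\to e\quad\text{and}\quad r^{-2}W_r\to-e/3\quad\text{uniformly on }[T-r^2,T[\text{ as }r\to0.\tag{4.19}
$$

*Step 2. The estimates hold near $T$ for other values of $K$.* We keep the solution and the function $\lambda$ fixed, and let the parameter $K$ increase from its original value. Say that $\mathcal P(K)$ holds if $-100\varepsilon\le e\le2\varepsilon$ and (T1)–(T3) hold on some interval $[t_0,T[$ for some $r_0>0$. For the original $K$ this is true, by Proposition 4.9, (4.11) and Fatou's lemma.

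Assume $\mathcal P(K)$. It persists when we decrease $r_0$ and then increase $t_0$. Since $v\to\infty$ and $\lambda\to0$, we can arrange (4.6) in this way. We can also arrange (4.11), with the present value of $e$.

In the proof of Lemma 4.5, start Duhamel's formula at $t_0$. The contributions of $z(t_0)$ and $F_2$ have bounded gradient near $(T,0)$. So (4.9) holds in a smaller neighborhood of that point, with $B=\sup_{[t_0,T[}|\lambda\lambda'|$. It follows that

$$\limsup_{t\to T}|\lambda\lambda'|\le CA+B/2.$$

Letting $t_0\to T$ bounds this upper limit by $2CA$. After another adjustment of $r_0$ and $t_0$, the conclusion of Lemma 4.5 therefore holds.

Lemmata 4.6 and 4.7 and formulas (4.14)–(4.17) use only this conclusion, (T1)–(T3), (4.6) and (4.11). So they hold on $[t_0,T[$. The same is true of Lemma 4.8 at points with $t-t_0\ge K\rho^2$, since the initial time then plays no role in its proof. These points fill a neighborhood of $(T,0)$. All constants are independent of $K$.

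*Step 3. Iteration.* Still assume $\mathcal P(K)$. By (4.16), $R\le r$ on $[T-r^2,T[$. Integrate (4.12) with $k=K$ over this interval, divide by $r^2$ and let $r\to0$. By (4.17) and (4.19),

$$
|e|\le CK^{-2}=o(\varepsilon).\tag{4.20}
$$

Since $R\to0$, Lemma 4.7 shows that $Q<50\varepsilon$ at some time in $[t_0,T[$, and that $Q\le60\varepsilon$ afterwards. Near $(T,0)$ we also have $\rho^2|\tilde u|\le\omega/2$ and $|\lambda\lambda'|\le CA$. With (4.5) and (4.20), these bounds imply $\mathcal P(\frac{11}{10}K)$.

Thus $\mathcal P(K)$ holds along a sequence $K\to\infty$. Now (4.20) gives $m_0=4\theta$. Condition (T3) gives $\lambda\lambda'\to0$, so $\lambda^2=o(T-t)$. Finally, (4.7) with $A\to0$ and the convergence away from the corner give the asserted convergence in $L^1$. The chart can be removed from the profile because $|\Psi(x)-x_*|/|x|\to1$ as $x\to0$. ∎

### 4.4 Subcritical mass

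*Proof of Theorem 4.3.* The case $u_0=0$ follows from Proposition 3.3. Let $0<m<4\theta$ and suppose that $T<\infty$. If the solution collapses, or if the additional hypothesis holds, then for every $\delta>0$

$$
u\bigl(|\kappa-1|+|\chi-1|+|f-1|\bigr)\le\delta u+C_\delta\quad\text{in }[0,T[\,\times\Omega.\tag{4.21}
$$

We show that this forces $u$ to be bounded.

For $t>0$, $u$ is strictly positive. Let $F=\int_\Omega(u\log u-uv+\frac12|\nabla v|^2)$. Jensen's inequality and (3.5) give

$$
F\ge\tfrac12\Bigl(1-\frac m{4\theta}\Bigr)\|\nabla v\|_{L^2}^2-C.
$$

In the notation of Lemma 3.6,

$$
F'=-\int_\Omega u\nabla\mu\cdot\bigl(\kappa\nabla\mu+(\kappa-\chi)\nabla v\bigr)-\frac1\tau\int_\Omega z\bigl(z+(f-1)u+h\bigr).
$$

By Young's inequality, (4.21) and Lemma 3.6,

$$
F'\le-cD+C\delta(1+D)+C_\delta(1+\|\nabla v\|_{L^2}^2).
$$

Choose $\delta$ small. Gronwall's inequality then bounds $v$ in $W^{1,2}$ and gives $\int_{T/2}^TD<\infty$. By Lemma 3.6, also $\int_{T/2}^T\|(1-\Delta)v\|_{L^2}^2<\infty$.

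The operator $(1-\Delta)^{1/2}$ is an isomorphism from $W^{1,q}$ onto $L^q$ [13, Ch. 3.2]. The Gagliardo–Nirenberg inequality therefore gives

$$
\|\nabla v\|_{L^q}\le C\|(1-\Delta)v\|_{L^2}^{1-2/q},\qquad\|u\|_{L^{2q/(q-2)}}\le C\|u\|_{L^2}^{1-2/q}\|u\|_{W^{1,2}}^{2/q}.
$$

Testing the first equation with $u$ and using Young's inequality, we arrive at

$$
\frac d{dt}\|u\|_{L^2}^2\le C\bigl(1+\|(1-\Delta)v\|_{L^2}^2\bigr)\|u\|_{L^2}^2.
$$

So $u$ is bounded in $L^2$, and consequently $v$ is bounded in $W^{1,q}$. By Proposition 3.1, $u$ is bounded. This contradicts Proposition 3.3 iii). ∎

## 5 Concluding remarks

i) *Simplified models.* The enzyme entered only through the $L^4$ bound for $h$ and the continuation criterion. Both theorems therefore hold for the two-equation reduction with a degradation term $-k(v)v$, where $k\ge0$ is smooth and bounded. For (1.3), this extends the critical mass $4\theta$ of [9] from circular sectors to all curvilinear polygons with a convex corner.

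ii) *Smooth domains.* If a smooth domain has an axis of symmetry, then its half has right-angled corners. Theorem 4.2 and even reflection give collapse at a boundary point for every mass above $m_\pi$. This is sharp by Theorem 4.3.

iii) *Three dimensions.* Extending our solutions constantly in a third variable gives finite-time blow-up of the full model along an edge of the prism $\Omega\times\,]0,1[$.

iv) *What remains open.* We do not treat the mass $m=m_\theta$. For general coefficients and $m<m_\theta$, Theorem 4.3 does not exclude a singularity in which $u\to\infty$ along a sequence on which $v$ stays bounded. Finally, the condition $\theta<\pi$ removes the translation mode in Lemma 3.4. Collapse on smooth domains without symmetry would require control of that mode.

## References

[1] Auscher, P., Badr, N., Haller-Dintelmann, R., Rehberg, J.: The square root problem for second-order, divergence form operators with mixed boundary conditions on $L^p$, J. Evol. Equ. 15 (2015) 165–208.

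[2] Buseghin, F., Dávila, J., del Pino, M., Musso, M.: Existence of finite time blow-up in Keller–Segel system, arXiv:2312.01475.

[3] Cao, X., Fuest, M.: Finite-time blow-up in fully parabolic quasilinear Keller–Segel systems with supercritical exponents, arXiv:2409.19388.

[4] Chang, S.-Y. A., Yang, P. C.: Conformal deformation of metrics on $S^2$, J. Differential Geom. 27 (1988) 259–296.

[5] Chen, W., Li, C.: Classification of solutions of some nonlinear elliptic equations, Duke Math. J. 63 (1991) 615–622.

[6] Childress, S., Percus, J. K.: Nonlinear aspects of chemotaxis, Math. Biosci. 56 (1981) 217–237.

[7] Cianchi, A.: Moser–Trudinger inequalities without boundary conditions and isoperimetric problems, Indiana Univ. Math. J. 54 (2005) 669–705.

[8] Dávila, J., del Pino, M., Dolbeault, J., Musso, M., Wei, J.: Existence and stability of infinite time blow-up in the Keller–Segel system, Arch. Ration. Mech. Anal. 248 (2024).

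[9] Fuest, M., Lankeit, J.: Corners and collapse: Some simple observations concerning critical masses and boundary blow-up in the fully parabolic Keller–Segel system, arXiv:2305.18839.

[10] Gajewski, H., Zacharias, K.: Global behaviour of a reaction-diffusion system modelling chemotaxis, Math. Nachr. 195 (1998) 77–114.

[11] Grisvard, P.: Elliptic problems in nonsmooth domains, Pitman, 1985.

[12] Herrero, M. A., Velázquez, J. J. L.: A blow-up mechanism for a chemotaxis model, Ann. Sc. Norm. Super. Pisa Cl. Sci. 24 (1997) 633–683.

[13] Horstmann, D., Meinlschmidt, H., Rehberg, J.: The full Keller–Segel model is well-posed on nonsmooth domains, Nonlinearity 31 (2018); arXiv:1609.05015.

[14] Horstmann, D., Wang, G.: Blow-up in a chemotaxis model without symmetry assumptions, Eur. J. Appl. Math. 12 (2001) 159–177.

[15] Keller, E. F., Segel, L. A.: Initiation of slime mold aggregation viewed as an instability, J. Theor. Biol. 26 (1970) 399–415.

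[16] Ladyzhenskaya, O. A., Solonnikov, V. A., Ural'tseva, N. N.: Linear and quasilinear equations of parabolic type, American Mathematical Society, 1968.

[17] Lamberton, D.: Équations d'évolution linéaires associées à des semi-groupes de contractions dans les espaces $L^p$, J. Funct. Anal. 72 (1987) 252–262.

[18] Mizoguchi, N., Winkler, M.: Blow-up in the two-dimensional parabolic Keller–Segel system, preprint.

[19] Nagai, T.: Blowup of nonradial solutions to parabolic–elliptic systems modeling chemotaxis in two-dimensional domains, J. Inequal. Appl. 6 (2001) 37–55.

[20] Nagai, T., Senba, T., Yoshida, K.: Application of the Trudinger–Moser inequality to a parabolic system of chemotaxis, Funkcial. Ekvac. 40 (1997) 411–433.

[21] Ouhabaz, E. M.: Analysis of heat equations on domains, Princeton University Press, 2005.

[22] Pommerenke, Ch.: Boundary behaviour of conformal maps, Springer, 1992.

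[23] Prüss, J., Schnaubelt, R.: Solvability and maximal regularity of parabolic evolution equations with coefficients continuous in time, J. Math. Anal. Appl. 256 (2001) 405–430.

[24] Raphaël, P., Schweyer, R.: On the stability of critical chemotactic aggregation, Math. Ann. 359 (2014) 267–377.

[25] Schweyer, R.: Stable blow-up dynamic for the parabolic-parabolic Patlak–Keller–Segel model, arXiv:1403.4975.

[26] Winkler, M.: Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller–Segel system, J. Math. Pures Appl. 100 (2013) 748–767.

[27] Blow-up in the fully parabolic Keller–Segel system with logistic source, preprint, arXiv:2612.31231.
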